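# Polar actions with non-flat sections on symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every polar action on a symmetric space of noncompact type is the canonical extension of a product of a hyperpolar action, a trivial action and polar actions on spaces of rank one. We deduce the classification of polar homogeneous foliations on these spaces, in all ranks and codimensions. The same method gives a local form of the hyperpolarity theorem for compact symmetric spaces, with a short proof that uses no classification.

## 1. Introduction

An isometric action is *polar* if it has a *section*: a connected complete totally geodesic submanifold that meets every orbit, always orthogonally. It is *hyperpolar* if the section is flat. If all orbits have the same dimension, they form a *homogeneous foliation*.

### Previous results

On an irreducible compact symmetric space of rank at least two, nontrivial polar actions are hyperpolar (Kollross–Lytchak [KL]). For globally defined polar foliations, this was proved by Lytchak [Ly] in codimension at least three and by Wiesendorf [Wi] in codimension two.

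In noncompact type the statement holds for reductive algebraic groups [KL], but fails in general [BDT, DV]. No substitute was known. Polar actions have been classified on real and complex hyperbolic spaces and in cohomogeneity one; see [DL2] for the history. Polar homogeneous foliations have been classified in three cases:

* flat sections (Berndt–Díaz-Ramos–Tamaru [BDT]);
* codimension two in irreducible spaces (Díaz-Ramos–Lorenzo-Naveiro [DL1]);
* ambient spaces of rank one (Díaz-Ramos–Lorenzo-Naveiro [DL2]).

According to [DL2], the main difficulty in larger codimension is that the sections "are not known to satisfy any restriction apart from being totally geodesic".

### New results

Let $M=G/K$ be of noncompact type, with base point $o$, Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and Cartan involution $\theta$. Let $\mathfrak q=\mathfrak l\oplus\mathfrak n_{\mathfrak q}$ be a parabolic subalgebra, where $\mathfrak l=\mathfrak q\cap\theta\mathfrak q$. We allow $\mathfrak q=\mathfrak g$.

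The totally geodesic submanifold $F_{\mathfrak q}=\exp(\mathfrak l\cap\mathfrak p)\cdot o$ is the product of a Euclidean space and irreducible *boundary components*. Each orbit of $\exp\mathfrak n_{\mathfrak q}$ meets it once, orthogonally. This defines a projection $\pi:M\to F_{\mathfrak q}$. Suppose that a connected subgroup of the transvection group of $F_{\mathfrak q}$ acts polarly. Then the $\pi$-preimages of its orbits are the orbits of a polar action on $M$ with the same section, called the *canonical extension* (see [DV]).

**Theorem A.** *Let a closed connected group of isometries act polarly on a symmetric space $M$ of noncompact type. Then there are a parabolic subalgebra $\mathfrak q$ and a splitting $F_{\mathfrak q}=F_0\times F_1\times\dots\times F_k$ such that the action has the same orbits as the canonical extension of a product of polar actions on the $F_i$, where:*

1. *the action on $F_0$ is hyperpolar;*
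2. *for $i\ge1$, $F_i$ is irreducible, and either the action on it is trivial or it has rank one.*

Thus every section is a product of a flat, boundary components, and totally geodesic subspaces of rank one boundary components. The theorem reduces the classification of polar actions to the hyperpolar and rank one cases. We do not classify those when there are singular orbits. Without singular orbits we obtain a complete list.

Fix a maximal abelian $\mathfrak a\subset\mathfrak p$ and simple restricted roots. For a set $\Phi$ of simple roots, put $\mathfrak a_\Phi=\bigcap_{\alpha\in\Phi}\ker\alpha$. Let $\mathfrak n_\Phi$ be the sum of the root spaces of the positive roots outside the span of $\Phi$. Let $H_\alpha\in\mathfrak a$ be dual to $\alpha$.

**Theorem B.** *Up to congruence, the polar homogeneous foliations of a symmetric space of noncompact type are exactly the orbit foliations of the connected groups with Lie algebra*
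$$
\mathfrak e\ \oplus\ \mathfrak n_\Phi\ \oplus\ \bigoplus_{\alpha\in\Psi}\big(\mathfrak e_\alpha\oplus(\mathfrak g_\alpha\ominus\mathfrak v_\alpha)\oplus\mathfrak g_{2\alpha}\big).
$$
*Here $\Phi$ is any set of simple roots, $\Psi$ is any set of isolated vertices of the Dynkin diagram of $\Phi$, $\mathfrak e\subset\mathfrak a_\Phi$ and $\mathfrak e_\alpha\subset\mathbb RH_\alpha$ are subspaces, and $\mathfrak v_\alpha\subset\mathfrak g_\alpha$ is an abelian subspace.*

The complement in $\mathfrak g_\alpha$ is taken for the usual positive definite inner product. Different data may give congruent foliations.

**Theorem C.** *Let $M$ be a simply connected symmetric space of nonnegative curvature. Let $L\subset M$ be a connected submanifold, not necessarily complete, with flat normal bundle. Suppose that each normal space is the tangent space of a totally geodesic submanifold (a section). Then $M=M_0\times\dots\times M_k$ and $L$ is locally a product $L_0\times\dots\times L_k$, where $L_0$ has flat sections and, for $i\ge1$, either $L_i$ is a point or $M_i$ has rank one.*

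*In particular, if $M$ is irreducible of rank at least two and $\dim L>0$, the sections are flat.*

This covers all isoparametric submanifolds in the sense of [HLO]. It contains the hyperpolarity theorems of [Ly, Wi], whose proofs need a foliation of the whole space.

### Method

The starting point is the work of Chen, Liu and Yang [CLY] on products of two space forms. To exclude diagonal sections, they show that the tangent direction commuting with a normal vector lies in the kernel of its shape operator (their Lemma 5.1). They also obtain rigidity by expanding Jacobi determinants into exponential modes and isolating the extreme ones, at imaginary time in positive curvature (their Lemma 6.3 and Section 7).

We apply these ideas to the space of Jacobi fields itself, viewed as a subspace of $\mathfrak g$. The modes become weight spaces, and the Ricci equation becomes an isotropy condition that couples different modes. Related kernel arguments for compact foliations appear in [LR, Lemma 4.2] and [Wi].

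## 2. Admissible subspaces

From now on, $M$ is the product of $\mathbb R^d$ and a simply connected symmetric space of compact type (§3) or noncompact type (§§4–6). Let $G$ be its transvection group, so that $\mathfrak g=\mathfrak k\oplus\mathfrak p=\mathbb R^d\oplus[\mathfrak g,\mathfrak g]$. We have $R(X,Y)Z=-[[X,Y],Z]$.

The metric on $\mathfrak p$ extends to a symmetric form $b$ on $\mathfrak g$ that is invariant under $\operatorname{ad}\mathfrak g$ and $\theta$ and definite on $\mathfrak k$. Orthogonality refers to $b$. Every $\theta$-stable subspace is nondegenerate. Subscripts $\mathfrak p,\mathfrak k$ denote projections, $V^E$ is the centralizer of $E$ in $V$, and $\operatorname{Lie}(E)$ is the subalgebra generated by $E$.

For a Lie triple system $\nu\subset\mathfrak p$, put $\mathfrak s=\nu+[\nu,\nu]$. Write the de Rham decomposition as $\nu=\nu_0\oplus\nu_1\oplus\dots\oplus\nu_k$, with $\nu_0$ abelian. The algebras $\mathfrak s_i=\operatorname{Lie}(\nu_i)$ commute and are mutually orthogonal. For $i\ge1$, $\mathfrak s_i$ is semisimple and has no nonzero proper $\theta$-stable ideal. It is therefore generated by $[\xi,\mathfrak s_i]$ for any $0\neq\xi\in\nu_i$.

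**Definition.** Let $V\subset\mathfrak g$ be a $\theta$-stable $\mathfrak s$-submodule. A subspace $W\subset V$ is *admissible* if
$$W_{\mathfrak p}=V_{\mathfrak p}\qquad\text{and}\qquad b([\mathfrak s,W],W)=0.$$

**Lemma 2.1.** *Let $W\subset V$ be admissible, $w\in W$ and $\xi\in\nu$.*

*(a) If $[\xi,w_{\mathfrak p}]=0$, then $[\xi,w]=0$. Hence $(W\cap V^E)_{\mathfrak p}=V^E_{\mathfrak p}$ for every $E\subset\nu$, and $W\cap\mathfrak k\subset V^{\mathfrak s}$.*

*(b) The image of $W$ in $V/V^\xi$ is Lagrangian for the symplectic form $\omega_\xi(u,v)=b([\xi,u],v)$.*

*(c) Let $E,E'\subset\nu$ commute with each other. If $w_{\mathfrak p}\perp V^E$, then the orthogonal projection $z$ of $w$ to $V^E$ commutes with $E'$.*

*Proof.* (a) The vector $[\xi,w]=[\xi,w_{\mathfrak k}]$ lies in $V_{\mathfrak p}$ and is orthogonal to $W$. So it vanishes.

(b) By (a), the image has dimension $\dim[\xi,V_{\mathfrak p}]$. The maps $\operatorname{ad}\xi:V_{\mathfrak p}\to V_{\mathfrak k}$ and $\operatorname{ad}\xi:V_{\mathfrak k}\to V_{\mathfrak p}$ are adjoint up to sign. So this dimension is $\frac12\dim V/V^\xi$.

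(c) We have $z\in\mathfrak k$. For $\eta\in E'$, the vector $[\eta,z]\in V^E_{\mathfrak p}$ is the projection of $[\eta,w]$ to $V^E$. It is therefore orthogonal to $W\cap V^E$, and vanishes by (a). ∎

If $\nu$ is irreducible and non-flat, there is an orthogonal $\theta$-stable decomposition
$$\mathfrak g=\mathfrak s\oplus\mathfrak z\oplus V,\qquad \mathfrak z=\mathfrak g^{\mathfrak s},\qquad V^{\mathfrak s}=0,\qquad[\mathfrak s+\mathfrak z,V]\subset V.\tag{1}$$
Here $V_{\mathfrak k}=[\nu,V_{\mathfrak p}]$, because an element of $V_{\mathfrak k}$ orthogonal to the right side commutes with $\nu$. Call such a $\nu$ *standard* if it is the tangent space of a de Rham factor of $M$, or is tangent to a non-flat de Rham factor of rank one.

**Lemma 2.2.** *(a) In (1), suppose that $V=0$, or that a hyperplane $\mathfrak a'$ in a maximal abelian subspace of $\mathfrak p$ commutes with $\mathfrak s+V$. Then $\nu$ is standard.*

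*(b) If the factors $\nu_1,\dots,\nu_k$ of a Lie triple system are standard, then $M=M_0\times\dots\times M_k$ with $\nu_i\subset T_oM_i$ for all $i$. For $i\geq 1$, either $\nu_i=T_oM_i$ or $M_i$ has rank one.*

*Proof.* (a) The algebra $\operatorname{Lie}(\mathfrak s+V)$ is a semisimple $\theta$-stable ideal. In the first case it equals $\mathfrak s$. In the second it commutes with $\mathfrak a'$, so it is orthogonal to $\mathfrak a'$ and has rank one.

(b) For $i\ge1$, let $M_i$ be the factor containing $\nu_i$. No nonzero vector of $T_oM_i$ commutes with $\nu_i$. So the other $\nu_j$ are orthogonal to $T_oM_i$. Let $M_0$ be the product of the remaining factors. ∎

## 3. Proof of Theorem C

Here $b$ is positive definite. Take $o\in L$, let $\nu$ be an irreducible non-flat factor of the normal space at $o$, and use (1). The whole normal space lies in $\mathfrak s+\mathfrak z$, so $V_{\mathfrak p}\subset T_oL$. We show that $\nu$ is standard.

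**Step 1: an admissible subspace.** For parallel normal fields $\xi_j$, the function $\langle R(\xi_1,\xi_2)\xi_3,\xi_4\rangle$ is constant. Indeed, $\nabla R=0$, and each term of the derivative has one tangent and three normal entries. Such terms vanish because normal spaces are Lie triple systems.

Take a curve in $L$ with initial velocity $X\in V_{\mathfrak p}$. Normal parallel transport along it, followed by ambient parallel transport back to $o$, gives isometric maps $\varphi_t:\nu\to\mathfrak p$ preserving triple brackets. The norm of $\sum_j[\varphi_t\xi_j,\varphi_t\eta_j]$ is given by curvature terms, so it is independent of $t$. Thus $\varphi_t$ extends to a homomorphism $\mathfrak s\to\mathfrak g$.

The derivative of these homomorphisms at $t=0$ is a cocycle. By Whitehead's lemma there is $B_X\in\mathfrak g$ with
$$[B_X,\xi]=-A_\xi X\qquad(\xi\in\nu),$$
where $A$ is the shape operator. The right side lies in $\mathfrak p\ominus\nu$, so we may replace $B_X$ by its component in $V_{\mathfrak k}$. Then $B_X$ is unique, hence linear in $X$. Put
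$$W=\{X+B_X:X\in V_{\mathfrak p}\}.$$

For $\xi,\eta\in\nu$, invariance of $b$ and the Jacobi identity give
$$b([\xi,X+B_X],Y+B_Y)=\langle A_\xi X,Y\rangle-\langle X,A_\xi Y\rangle=0,$$
$$b([[\xi,\eta],X+B_X],Y+B_Y)=-\langle R(X,Y)\xi,\eta\rangle-\langle[A_\xi,A_\eta]X,Y\rangle=0.$$
The last equality is the Ricci equation for a flat normal bundle. So $W$ is admissible.

**Step 2: imaginary time.** Fix $0\ne\xi\in\nu$ and put $D=-i\operatorname{ad}\xi$. Let $V_\lambda$ and $\mathfrak s_\lambda$, $\lambda\in\mathbb R$, be its eigenspaces in $V_{\mathbb C}$ and $\mathfrak s_{\mathbb C}$. Extend $b$ bilinearly. If $w\in W_{\mathbb C}\cap V_{\ge0}$, then
$$0=b(Dw,\bar w)=\sum_{\lambda\ge0}\lambda|w_\lambda|^2,$$
so $w\in W_0:=W_{\mathbb C}\cap V_0$. The projection $W_{\mathbb C}\to V_{<0}$ therefore has kernel $W_0$, and it is onto by Lemma 2.1(b). This is the counterpart of the nonvanishing of the leading coefficient in [CLY, §7].

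It follows that, in the Grassmannian,
$$\lim_{t\to+\infty}e^{-tD}W_{\mathbb C}=W_0\oplus V_{<0}.$$
The automorphisms $e^{-tD}$ preserve $b$ and $\mathfrak s_{\mathbb C}$, so the limit still satisfies the isotropy condition. Since $b$ pairs $V_{>0}$ perfectly with $V_{<0}$, we obtain
$$[\mathfrak s_\mu,W_0]=0,\qquad[\mathfrak s_\mu,V_{<0}]\subset V_{\le0}\qquad(\mu>0).\tag{2}$$

By conjugation, $W_0$ commutes with all $\mathfrak s_\mu$, $\mu\ne0$. These generate $\mathfrak s_{\mathbb C}$, so $W_0=0$. Lemma 2.1(a) now gives $V^\xi_{\mathfrak p}=0$. Consequently:

$(*)$ If $a\in\mathfrak p$ commutes with $\xi$ and preserves $V$, then $[a,V^\xi]\subset V^\xi_{\mathfrak p}=0$.

**Step 3: conclusion.** By Lemma 2.2(a) we may assume $V\ne0$. A maximal abelian $\mathfrak b\subset\nu$ then has a nonzero weight on $V_{\mathbb C}$. A nonzero $\xi$ in the kernel of this weight would contradict $(*)$. So $\nu$ has rank one.

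Fix $0\ne\xi\in\nu$. We now have $\mathfrak p^\xi=\mathbb R\xi\oplus\mathfrak z_{\mathfrak p}$. Choose a maximal abelian subspace $\mathbb R\xi\oplus\mathfrak a'$ with $\mathfrak a'\subset\mathfrak z$. The $\mathfrak s$-module $V'=[\mathfrak a',V]$ meets $V^\xi$ trivially, by $(*)$. By (2), $V'_{<0}$ is then an $\mathfrak s_{\mathbb C}$-submodule. As $\mathfrak s$ is semisimple, $D$ has trace zero on it. Hence $V'_{<0}=0$, and so $V'=0$. By Lemma 2.2(a), $\nu$ is standard.

Lemma 2.2(b) gives a splitting of $M$ adapted to the normal space at each point. Normal parallel transport moves the irreducible factors continuously, so the splitting is the same along $L$. Hence $TL$ is a sum of constant rank subbundles tangent to the $M_i$. By the constant rank theorem, $L$ is locally the product of its projections. ∎

## 4. Tools for nonpositive curvature

A *polar pair* $(\mathfrak h,\nu)$ consists of a subalgebra $\mathfrak h\subset\mathfrak g$ and a Lie triple system $\nu$ with
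$$\mathfrak h\perp\mathfrak s,\qquad\mathfrak h_{\mathfrak p}=\mathfrak p\ominus\nu.$$
Then $\mathfrak h$ is admissible in $\mathfrak s^\perp$, because $b([x,X],Y)=b(x,[X,Y])$. The pair is *reduced* if $\mathfrak h+\mathfrak s$ lies in no proper parabolic subalgebra.

We view $G$ as the identity component of a real algebraic group, with $\mathbb R^d$ realized by positive diagonal matrices. We use these classical facts.

* **(F1)** A linear Lie algebra and its algebraic hull have the same derived algebra [Bo, §7].
* **(F2)** The identity component of a real linear algebraic group is a product $TC$, with $T$ connected and triangularizable over $\mathbb R$ and $C$ compact. In a reductive group, every connected triangularizable subgroup is conjugate into the Iwasawa subgroup $AN$ [Mo2, Vi].
* **(F3)** An algebraic subalgebra of a real semisimple Lie algebra lies in a proper parabolic subalgebra if its unipotent radical is nonzero [BT]. Otherwise it is stable under some Cartan involution [Mo1].

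Recall also that an isometric action on a connected manifold is transitive if it has an open orbit.

**Lemma 4.1.** *Let $\mathfrak g$ be semisimple without compact ideals. If a subalgebra $\mathfrak j$ has $\mathfrak j_{\mathfrak p}=\mathfrak p$ and lies in no proper parabolic subalgebra, then $\mathfrak j=\mathfrak g$.*

*Proof.* By (F3), the algebraic hull of $\mathfrak j$ is stable under a Cartan involution. Being transitive, it contains the $(-1)$-eigenspace, and so equals $\mathfrak g$. Apply (F1). ∎

For a reduced pair, $\operatorname{Lie}(\mathfrak h+\mathfrak s)$ therefore projects onto $[\mathfrak g,\mathfrak g]$. This gives:

**(R)** *For a reduced pair, every subspace normalized by $\mathfrak h$ and $\mathfrak s$ is an ideal of $\mathfrak g$. If it is also orthogonal to $\mathfrak s$, it commutes with $\mathfrak s$.*

The second assertion follows from invariance of $b$.

**Lemma 4.2.** *Let $(\mathfrak h,\nu)$ be a polar pair and $\mathfrak b\subset\nu$ maximal abelian. There is a maximal abelian $\mathfrak a=\mathfrak b\oplus\mathfrak a'\subset\mathfrak p$, with $\mathfrak a'\perp\mathfrak b$, such that:*

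1. *$(\mathfrak h+\mathfrak a',\nu)$ is a polar pair, and $\mathfrak h+\mathfrak a'$ has derived algebra $[\mathfrak h,\mathfrak h]$;*
2. *for each root $\beta$ of $\mathfrak a$ vanishing on $\mathfrak b$, $\mathfrak h$ contains $\mathfrak g_\beta$ or $\mathfrak g_{-\beta}$;*
3. *$[\mathfrak a',\mathfrak s]=0$.*

*Proof.* Write $\mathfrak g^{\mathfrak b}=\mathfrak b\oplus\mathfrak g'$ as an orthogonal sum of ideals. Then $\mathfrak g'_{\mathfrak p}=(\mathfrak p\ominus\nu)^{\mathfrak b}$. By Lemma 2.1(a), $\mathfrak h^{\mathfrak b}\subset\mathfrak g'$ projects onto $\mathfrak g'_{\mathfrak p}$. Denote the corresponding connected groups by capital letters. Then $H^{\mathfrak b}$ is transitive on $G'o$. Since $\exp\mathfrak b$ is central in $G^{\mathfrak b}$, it is transitive on every $G'$-orbit in $G^{\mathfrak b}o$.

Write the identity component of the Zariski closure of $H^{\mathfrak b}$ as $TC$. By (F2), $T\subset AN'$ for an Iwasawa subgroup $AN'$ of $G^{\mathfrak b}$. These subgroups are all conjugate under $K\cap G^{\mathfrak b}$, so we may take $\mathfrak a=\mathfrak b\oplus\mathfrak a'\subset\mathfrak p$. The compact group $C$ fixes some $x\in G^{\mathfrak b}o$, and
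$$A'N'x\subset G'x=H^{\mathfrak b}x\subset Tx.$$
Since $AN'$ acts freely, $A'N'\subset T$. Thus $\mathfrak a'+\mathfrak n'$ lies in the algebraic hull of $\mathfrak h$. As $\mathfrak a'\perp\mathfrak s$ and $\mathfrak n'=[\mathfrak a',\mathfrak n']$, assertions 1 and 2 follow from (F1).

For $a\in\mathfrak a'$ and $J\in[\nu,\nu]$, the vector $[J,a]$ lies in $\mathfrak p\ominus\nu$. By assertion 1 it is orthogonal to $\mathfrak h$, so it vanishes. Thus $a$ commutes with all conjugates of $\mathfrak b$ under $\exp[\nu,\nu]$. These cover $\nu$. ∎

The next proof is a version of the moment map argument for stability of quiver representations.

**Lemma 4.3.** *Let $V$ be a finite-dimensional module over a real semisimple Lie algebra $\mathfrak t$, with $V^{\mathfrak t}=0$. If a subspace $W$ has $\dim\mathfrak tW\le\dim W$, then $\mathfrak tW=W$.*

*Proof.* Complexify. Choose an orthonormal basis $x_j$ of a compact real form, and a Hermitian product on $V$ making the $x_j$ skew-Hermitian. The Casimir operator $C=-\sum x_j^2$ is positive definite. Put $y_j=C^{-1/2}x_j$, so that $\sum y_j^*y_j=\sum y_jy_j^*=1$.

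Let $P,Q$ be the orthogonal projections onto $W$ and $C^{-1/2}\mathfrak tW$. Then $y_jP=Qy_jP$. In the Hilbert–Schmidt norm,
$$\dim W=\sum\|Qy_jP\|^2\le\sum\|Qy_j\|^2=\dim\mathfrak tW.$$
Equality forces $Qy_j=y_jP$, and taking adjoints gives $y_jQ=Py_j$. So $P$ commutes with $[y_j,y_l]=C^{-1}[x_j,x_l]$, hence with $C^{-1}\mathfrak t$. It then commutes with $\sum(C^{-1}x_j)^2=-C^{-1}$, hence with $\mathfrak t$. Thus $W$ is a submodule, and it has no trivial summand. ∎

The next proof is modelled on A. Gray's argument that quaternionic submanifolds are totally geodesic.

**Lemma 4.4.** *Let $\mathfrak t,\mathfrak c\subset\mathfrak g$ be commuting subalgebras, with $\mathfrak t$ semisimple. Let $V$ be a nondegenerate subspace invariant under both, with $V^{\mathfrak t}=0$. Suppose that the orthogonal projection $U$ of a subalgebra $\mathfrak h$ to $V$ is a $\mathfrak t$-submodule, and that $U\subset\mathfrak h+\mathfrak c$. Then $\operatorname{Lie}(U)$ lies in $\mathfrak h+\mathfrak c$ and is normalized by $\mathfrak t$ and by $\mathfrak h\cap(U+\mathfrak c)$.*

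*Proof.* Note that $\mathfrak c\perp V=[\mathfrak t,V]$. Choose a linear map $\kappa:U\to\mathfrak c$ with $Y+\kappa Y\in\mathfrak h$. Define $\mathfrak t$-linear maps $T_Y:U\to V/U$ by $T_YZ=[\kappa Y,Z]\bmod U$. Projecting $[Y+\kappa Y,Z+\kappa Z]\in\mathfrak h$ to $V$ gives
$$T_YZ-T_ZY=-\operatorname{pr}_V[Y,Z]\bmod U.$$

The right side is $\mathfrak t$-equivariant. Writing out equivariance of the left side gives $T_{xY}Z=T_{xZ}Y$ for $x\in\mathfrak t$. So, for fixed $x$, the map $\sigma(Y,Z)=T_{xY}Z$ is symmetric, and therefore $\mathfrak t$-linear in each variable separately. For $y,z\in\mathfrak t$ we get
$$yz\,\sigma(Y,Z)=\sigma(yY,zZ)=zy\,\sigma(Y,Z).$$
Hence $\sigma(Y,[y,z]Z)=0$. Since $[\mathfrak t,\mathfrak t]U=\mathfrak tU=U$, we conclude that $\sigma=0$, and then that $T=0$.

Thus $\kappa U$ lies in the normalizer $\mathfrak c_U$ of $U$ in $\mathfrak c$. So does $\mathfrak h\cap\mathfrak c$, because $\operatorname{pr}_V$ commutes with $\mathfrak c$. This proves the assertion about normalizing.

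Put $U_1=U$ and $U_{j+1}=U_j+[U,U_j]$. These spaces are $\mathfrak c_U$-invariant, and $U_1\subset\mathfrak h+\mathfrak c_U$. Suppose $U_j\subset\mathfrak h+\mathfrak c_U$. For $Y\in U$ and $Z\in U_j$, choose $c,c'\in\mathfrak c_U$ with $Y+c,\,Z+c'\in\mathfrak h$. Then
$$[Y,Z]=[Y+c,Z+c']-[c,Z]-[Y,c']-[c,c']\in\mathfrak h+\mathfrak c_U.$$
Induction finishes the proof. ∎

## 5. Reduced pairs

**Theorem 5.1.** *If $(\mathfrak h,\nu)$ is a reduced polar pair, then every irreducible non-flat factor $\nu_1$ of $\nu$ is standard.*

### 5.1. Reduction to $\nu=\nu_1$

Write $\nu=\nu_1\oplus\nu'$ and $\mathfrak s=\mathfrak s_1\oplus\mathfrak s'$. We show that $(\operatorname{Lie}(\mathfrak h+\mathfrak s'),\nu_1)$ is a polar pair. It is then clearly reduced.

Decompose
$$\mathfrak s^\perp=V_{00}\oplus V_{10}\oplus V_{01}\oplus V_{11}.$$
The first index is $0$ where $\mathfrak s_1$ acts trivially and $1$ where it has no trivial summand. The second index refers likewise to $\mathfrak s'$. The summands are orthogonal and $\theta$-stable. The space $V_{00}$ is a subalgebra preserving $V_{11}$.

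Let $\mathfrak d=\{X\in\mathfrak h:X_{\mathfrak p}\in V_{11}\}$. Apply Lemma 2.1(a), and Lemma 2.1(c) with $(E,E')=(\nu',\nu_1)$ and $(\nu_1,\nu')$. This gives
$$\mathfrak h=\mathfrak h^{\mathfrak s'}+\mathfrak d+\mathfrak h^{\mathfrak s_1},\qquad\mathfrak d\subset V_{11}\oplus V_{00}.\tag{3}$$
Hence the projection $U$ of $\mathfrak h$ to $V_{11}$ is also the projection of $\mathfrak d$. It is admissible in $V_{11}$ and lies in $\mathfrak h+V_{00}$.

We claim that $U$ is an $\mathfrak s_1$-module. For $\zeta\in\nu'$, put $I=[\zeta,V_{11}]$ and $U_\zeta=U\cap I$. Lemma 2.1, with $E=\{\zeta\}$ and $E'=\nu_1$, gives
$$U=(U\cap V_{11}^\zeta)\oplus U_\zeta,\qquad\dim U_\zeta=\tfrac12\dim I.$$
The space $I\cap U_\zeta^\perp$ has the same dimension as $U_\zeta$. It contains both $[\mathfrak s_1,U_\zeta]$ and $[\zeta,U_\zeta]$. Lemma 4.3 and the invertibility of $\operatorname{ad}\zeta$ on $I$ yield
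$$U_\zeta=[\mathfrak s_1,U_\zeta]=I\cap U_\zeta^\perp=[\zeta,U_\zeta]=[\zeta,U].$$
So $U$ is an $\mathfrak s'$-submodule of $V_{11}$. Therefore $U=[\nu',U]=\sum_\zeta U_\zeta$, which is $\mathfrak s_1$-invariant. This proves the claim.

Apply Lemma 4.4 with $\mathfrak t=\mathfrak s_1$, $\mathfrak c=V_{00}$ and $V=V_{11}$. It shows that $\operatorname{Lie}(U)$ is orthogonal to $\mathfrak s$ and normalized by $\mathfrak d$. For $X\in\mathfrak d$ and $x\in\mathfrak s_1$ we have $[X,x]\in U$. Hence $\operatorname{Ad}(e^X)x\in x+\operatorname{Lie}(U)$, which is orthogonal to $\mathfrak s'$.

Let $H$ be the connected group with Lie algebra $\mathfrak h$. By (3), every element of $H$ near the identity has the form $h'e^Xh''$, where $h'$ centralizes $\mathfrak s'$, $X\in\mathfrak d$, and $h''$ centralizes $\mathfrak s_1$. By analyticity, $\operatorname{Ad}(H)\mathfrak s_1\perp\mathfrak s'$. Since $\mathfrak h$ is $\operatorname{Ad}(H)$-invariant, we get
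$$\operatorname{Ad}(H)\mathfrak s_1\perp\mathfrak h+\mathfrak s'.\tag{4}$$

It remains to pass to brackets. The Killing field of $Y\in\mathfrak g$ satisfies
$$\langle Y(go),g_*\eta\rangle=b(Y,\operatorname{Ad}(g)\eta)\qquad(g\in G,\ \eta\in\mathfrak p).\tag{5}$$
Choose a complement $\mathfrak m$ to $\mathfrak h\cap\mathfrak k$ in $\mathfrak h$. The map
$$\mathfrak m\times\nu'\times\nu_1\ni(X,\zeta,\xi)\longmapsto go,\qquad g=e^Xe^\zeta e^\xi,$$
is a chart near $o$. Tangent vectors to the slice $\xi=\text{const}$ at $go$ are values of fields in $\mathfrak h+\operatorname{Ad}(e^X)\mathfrak s'$. As $\operatorname{Ad}(g)\nu_1\subset\operatorname{Ad}(e^X)\mathfrak s_1$, the normal space of the slice is $g_*\nu_1$.

By (4) and (5), all fields in $\mathfrak h+\mathfrak s'$ are tangent to the slices. So are their iterated brackets. Hence $\operatorname{Lie}(\mathfrak h+\mathfrak s')$ is orthogonal to $\operatorname{Ad}(e^\xi)\nu_1$ for all small $\xi\in\nu_1$, and thus to $\mathfrak s_1$. Its projection to $\mathfrak p$ is $\mathfrak p\ominus\nu_1$, as required.

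From now on $\nu=\nu_1$, and we use (1). Let $W$ be the projection of $\mathfrak h\subset\mathfrak z\oplus V$ to $V$. It is admissible, and $W\to V_{\mathfrak p}$ is an isomorphism by Lemma 2.1(a).

### 5.2. The case $\operatorname{rank}\nu\ge2$

Fix a maximal abelian $\mathfrak b\subset\nu$, with real weight spaces $V_\lambda$ and root spaces $\mathfrak s_\alpha$. For a line $\ell\subset\mathfrak b^*$, the space $V_\ell=\bigoplus_{\lambda\in\ell}V_\lambda$ is the centralizer in $V$ of a hyperplane of $\mathfrak b$. By Lemma 2.1(a),
$$W=\sum_\ell W\cap V_\ell.$$

For $\lambda\ne0$, let $P_\lambda$ be the projection of $W$ to $V_\lambda$. It is also the projection of $W\cap V_{\mathbb R\lambda}$. Put $Q_\lambda=V_\lambda\cap P_{-\lambda}^\perp$. We have
$$Q_\lambda\subset P_\lambda,\qquad[\mathfrak s_\alpha,P_\lambda]\subset Q_{\lambda+\alpha}\quad\text{if }\alpha\notin\mathbb R\lambda.\tag{6}$$
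For the first inclusion, take $\xi\in\mathfrak b$ generic. Then $\omega_\xi(Q_\lambda,W)=0$, so $Q_\lambda\subset W+V_0$ by Lemma 2.1(b). For the second, put $\mu=-\lambda-\alpha$, and take $x\in\mathfrak s_\alpha$, $w\in W\cap V_{\mathbb R\lambda}$ and $w'\in W\cap V_{\mathbb R\mu}$. Since $\lambda$ and $\mu$ are independent,
$$0=b([x,w],w')=b([x,w_\lambda],w'_\mu).$$

The root system of $\mathfrak s$ is irreducible of rank at least two. So, given $\lambda\ne0$, some root $\alpha$ is neither proportional nor orthogonal to $\lambda$. Take $0\ne x\in\mathfrak s_\alpha$. By (6), both $\operatorname{ad}x\operatorname{ad}\theta x$ and $\operatorname{ad}\theta x\operatorname{ad}x$ map $P_\lambda$ into $Q_\lambda$. Their difference acts on $V_\lambda$ by a nonzero scalar. Hence $P_\lambda=Q_\lambda$, that is, $P_\lambda\perp P_{-\lambda}$.

It follows that $b([\xi,w],[\xi,w'])=0$ for all $w,w'\in W$ and $\xi\in\mathfrak b$. As $\mathfrak b$ was arbitrary, this holds for all $\xi\in\nu$. So $b([\xi,w],[\eta,w'])$ is skew in $\xi,\eta\in\nu$. It is also symmetric in them, because $b([[\xi,\eta],w],w')=0$. Therefore $[\nu,W]$ is totally isotropic.

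Now $[\nu,W]$ lies in $V\cap W^\perp$, which has dimension $\dim V_{\mathfrak k}$. It also projects onto $[\nu,V_{\mathfrak p}]=V_{\mathfrak k}$. Hence $[\nu,W]=V\cap W^\perp$, and
$$[\nu,W]\subset V\cap[\nu,W]^\perp=W.$$

So $W$ is an $\mathfrak s$-module. By Lemma 4.4 with $\mathfrak t=\mathfrak s$ and $\mathfrak c=\mathfrak z$, the algebra $\operatorname{Lie}(W)$ is orthogonal to $\mathfrak s$ and normalized by $\mathfrak h$ and $\mathfrak s$. By (R) it commutes with $\mathfrak s$. Thus $W=0$ and $V=0$, and $\nu$ is standard.

### 5.3. The case $\operatorname{rank}\nu=1$

Apply Lemma 4.2 with $\mathfrak b=\mathbb R\xi$, and replace $\mathfrak h$ by $\mathfrak h+\mathfrak a'$. Then $\mathfrak g,\mathfrak h,\mathfrak z,V$ and $W$ are sums of $\mathfrak a'$-weight spaces. We denote these by $\mathfrak g(\gamma)$, $\mathfrak h(\gamma)$, and so on.

Let $\gamma\ne0$. The space $W(\gamma)\oplus W(-\gamma)$ projects isomorphically onto $(V(\gamma)\oplus V(-\gamma))_{\mathfrak p}$. Hence
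$$\dim W(\gamma)+\dim W(-\gamma)=\dim V(\gamma).\tag{7}$$
So $V(\gamma)\cap W(-\gamma)^\perp$ has dimension $\dim W(\gamma)$. It contains $[\mathfrak s,W(\gamma)]$. By Lemma 4.3, $W(\gamma)$ is an $\mathfrak s$-module.

**Claim.** *$\mathfrak h(\gamma)$ is an $\mathfrak s$-module for every $\gamma\ne0$.*

The roots vanishing on $\mathfrak a'$ are multiples of one indivisible root $\alpha$. Their root spaces generate a simple ideal $\mathfrak f$ of $\mathfrak g(0)$, of real rank one, which contains $\mathfrak s$.

Put $\mathfrak j=\operatorname{Lie}(\mathfrak h(0)+\mathfrak s)$. Then $\mathfrak j_{\mathfrak p}=\mathfrak g(0)_{\mathfrak p}$. Proper parabolic subalgebras of $\mathfrak f$ are minimal, so they cannot contain the noncompact simple algebra $\mathfrak s$. By Lemma 4.1, $\mathfrak j$ projects onto $\mathfrak f$. So $\mathfrak j\cap\mathfrak f$ is a nonzero ideal of $\mathfrak f$, and
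$$\mathfrak f\subset\operatorname{Lie}(\mathfrak h(0)+\mathfrak s).\tag{8}$$

If $\mathfrak z(\gamma)\subset\mathfrak h$, then $\mathfrak h(\gamma)=\mathfrak z(\gamma)\oplus W(\gamma)$, and the claim holds for $\gamma$.

Suppose instead that $\mathfrak z(\gamma)\not\subset\mathfrak h$. Extend $\gamma$ to $\beta\in\mathfrak a^*$ by $\beta(\xi)=0$. Since $\mathfrak z(\pm\gamma)\subset\mathfrak g_{\pm\beta}$, the form $\beta$ is a root and $\mathfrak g_\beta\not\subset\mathfrak h$. Lemma 4.2 gives $\mathfrak g_{-\beta}\subset\mathfrak h$. By the previous paragraph, $\mathfrak h(-\gamma)$ is an $\mathfrak s$-module. By (8), it is an $\mathfrak f$-module containing $\mathfrak g_{-\beta}$.

The root $\alpha$ belongs to a base of the root system, so
$$\mathfrak g(-\gamma)=\bigoplus_{j\in\mathbb Z}\mathfrak g_{-\beta+j\alpha}.$$
The coroot of $\alpha$ lies in $\mathbb R\xi$ and acts on the $j$-th summand by $2j$. An $\mathfrak{sl}_2$-module with only even weights is generated by its zero weight space. Hence $\mathfrak h(-\gamma)=\mathfrak g(-\gamma)$. Now (7) gives $W(\gamma)=0$, so $\mathfrak h(\gamma)\subset\mathfrak z$. This proves the claim.

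The subalgebra generated by all $\mathfrak h(\gamma)$, $\gamma\ne0$, is thus orthogonal to $\mathfrak s$ and normalized by $\mathfrak h$ and $\mathfrak s$. By (R) it lies in $\mathfrak z$. So $W(\gamma)=0$ for all $\gamma\ne0$, and (7) gives $[\mathfrak a',V]=0$. By Lemma 2.2(a), $\nu$ is standard. This proves Theorem 5.1. ∎

## 6. Proofs of Theorems A and B

We allow connected Lie subgroups $H\subset G$ with closed orbits, since passing to the closure does not change such orbits. Let $H$ act polarly. Choose $o$ on an orbit of maximal dimension, let $\Sigma$ be the section through $o$, and put $\nu=T_o\Sigma$.

The Killing fields in $\mathfrak h$ are orthogonal to $\Sigma$ everywhere. By (5), this says that $\mathfrak h\perp\mathfrak s$. So $(\mathfrak h,\nu)$ is a polar pair; this is the usual polarity criterion, cf. [BDT, Theorem 4.1].

**Lemma 6.1.** *Any subalgebra $\mathfrak h'$ with $\mathfrak h\subset\mathfrak h'\subset\mathfrak s^\perp$ has the same orbits as $\mathfrak h$. In particular, if $M=\prod M_i$ and $\nu=\bigoplus(\nu\cap T_oM_i)$, then the orbits are those of a product of polar actions on the $M_i$.*

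*Proof.* The algebra $\mathfrak h'$ is $\operatorname{Ad}(H)$-invariant. By (5), its fields are orthogonal to every section $h\Sigma$, and hence tangent to all $H$-orbits of maximal dimension. These orbits fill a dense set. So the flows preserve the distance function to each $H$-orbit, and therefore each orbit. For the second assertion, take for $\mathfrak h'$ the sum of the projections of $\mathfrak h$ to the factors. ∎

**Proof of Theorem A.** Let $\mathfrak q$ be minimal among the parabolic subalgebras containing $\mathfrak h+\mathfrak s$. As $\mathfrak s$ is $\theta$-stable, $\Sigma\subset F:=F_{\mathfrak q}$. Let $\mathfrak g_F\subset\mathfrak l$ be the transvection algebra of $F$, and let $\mathfrak h_F$ be the image of $\mathfrak h$ under the natural homomorphism $\mathfrak q\to\mathfrak g_F$.

The kernel of this homomorphism is orthogonal to $\mathfrak g_F\supset\mathfrak s$. By Lemma 6.1, adding it to $\mathfrak h$ does not change the orbits. So the $H$-orbits are the $\pi$-preimages of the $H_F$-orbits. The latter are closed and have $\Sigma$ as a section.

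A proper parabolic subalgebra of $\mathfrak g_F$ pulls back to a parabolic subalgebra of $\mathfrak g$ strictly inside $\mathfrak q$. So $(\mathfrak h_F,\nu)$ is reduced. Now apply Theorem 5.1, Lemma 2.2(b) and Lemma 6.1 to $F$. ∎

**Proof of Theorem B.** We use three known results.

* Every homogeneous foliation of a Hadamard manifold is the orbit foliation of a closed connected solvable group [BDT, Proposition 2.2].
* Every hyperpolar homogeneous foliation of an irreducible space of noncompact type is a canonical extension of a product. The factors are a foliation of Euclidean space by parallel affine subspaces and homogeneous codimension one foliations of rank one spaces [BDT, Main Theorem].
* Up to congruence, the polar homogeneous foliations of a rank one space are the foliation by points and the orbit foliations of the algebras $\mathfrak e_\alpha\oplus(\mathfrak g_\alpha\ominus\mathfrak v_\alpha)\oplus\mathfrak g_{2\alpha}$, with $\mathfrak v_\alpha$ abelian [DL2, Theorem C].

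Each group in Theorem B is a closed subgroup of $AN$, so it acts freely. By the third result, its action is the canonical extension of a product of polar actions. So it defines a polar homogeneous foliation.

Conversely, take a polar homogeneous foliation, with $H$ solvable. Pass to $F$ as in the proof of Theorem A. The pair $(\mathfrak h_F,\nu)$ is reduced, and $\mathfrak h_F$ is solvable. Apply Lemma 4.2 to it. Then $\mathfrak h'=\mathfrak h_F+\mathfrak a'$ is solvable too. Put
$$U=[\mathfrak a',\mathfrak h'],\qquad I=[\mathfrak a',\mathfrak g_F].$$

We have $\mathfrak h'=(\mathfrak h')^{\mathfrak a'}\oplus U$ and $U_{\mathfrak p}=I_{\mathfrak p}$, so $\dim U\ge\frac12\dim I$. Cartan's criterion, applied in each simple ideal, gives $b(U,U)=0$. Thus $U=I\cap U^\perp$. Since $\mathfrak s$ preserves $I$, admissibility now gives $[\mathfrak s,U]\subset U$. By (R), $\operatorname{Lie}(U)$ is a solvable ideal of $[\mathfrak g_F,\mathfrak g_F]$, hence zero. So $I=0$, and $\mathfrak a'$ is central in $\mathfrak g_F$.

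Consequently $\nu_0$ is the sum of a subspace of the Euclidean factor and a maximal abelian subspace for each non-flat irreducible factor of $F_0$. By Lemma 6.1, the foliation of $F$ is a product over all its de Rham factors. Each factor is a polar homogeneous foliation.

On the Euclidean factor the group acts by translations, so the leaves are parallel affine subspaces. On each other factor the foliation is hyperpolar, or is by points, or the factor has rank one. Apply the second result to the hyperpolar factors.

An iterated canonical extension is a canonical extension, since parabolic subalgebras of $\mathfrak g_F$ pull back to parabolic subalgebras of $\mathfrak g$. So the original foliation is the canonical extension, from some $F_{\mathfrak q'}$, of a product of an affine foliation, foliations by points, and polar homogeneous foliations of rank one spaces.

Conjugate $\mathfrak q'$ to the standard parabolic subalgebra of a set $\Phi$. The rank one factors of $F_{\mathfrak q'}$ correspond to the isolated vertices of $\Phi$. Apply the third result to each of them. All Iwasawa decompositions of such a factor are conjugate under the Levi subgroup, so the foliation takes the stated form. ∎
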